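\documentclass[12pt]{amsart}
\usepackage[a4paper, margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\Kbar{{\overline{K}}}
\def\Qbar{{\overline{\Q}}}
\def\prim{\mathrm{prim}}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}
\title[Local-global principle for rationality of cubic fourfolds]
{The local-global principle for rationality of smooth cubic fourfolds}
\author{Claude}
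\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A variety is rational over a field if it is birational over that field to a
projective space. We show that the local-global principle for rationality fails
for smooth cubic fourfolds: over every number field, there are smooth cubic
fourfolds which are irrational, but become rational over every completion.
They contain four pairwise disjoint conjugate planes. We prove that a
Galois-generic cubic fourfold containing four disjoint planes is rational exactly
when the Galois group does not permute the planes transitively. The proof of
irrationality combines the theory of atoms of Katzarkov, Kontsevich, Pantev, and Yu
with a calculation of spinor norms in $\ell$-adic cohomology for all primes $\ell$.
\end{abstract}

\section{Introduction}

Let $X \subset \PP^5_K$ be a smooth cubic fourfold over a number field $K$.
For an extension $F/K$, we call $X$ {\em rational over $F$} if $X_F$ is birational
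to $\PP^4_F$ over $F$. The {\em local-global principle for rationality} asserts that
$X$ is rational over $K$ as soon as it is rational over the completion $K_v$ at
every place $v$ of $K$. We disprove this principle over every number field.
We do so by deciding the rationality of the Galois-generic members of one family
of cubic fourfolds.

Our results are as follows.

\begin{thm}[see Subsection \ref{Subsection:Counterexamples}]
\label{Main1}
Over every number field $K$, there is a smooth cubic fourfold $X \subset \PP^5_K$
which is rational over $K_v$ for every place $v$ of $K$, and is not rational over $K$.
\end{thm}

\begin{thm}[see Section \ref{Section:Criterion}]
\label{Main2}
Let $X$ be a smooth cubic fourfold over a number field $K$. Let
$P_1,\ldots,P_4 \subset X_{\Kbar}$ be pairwise disjoint planes permuted by
$\Gal(\Kbar/K)$, and let $L/K$ be the smallest extension over which each of them is
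defined. Let
\[ T_2 \subset H^4_{\text{\'et}}\big(X_{\Kbar},\Q_2(2)\big) \]
be the orthogonal complement of the four planes and of the square of the hyperplane
class. Assume that the image of $\Gal(\Kbar/L)$ in the orthogonal group $\Or(T_2)$
is Zariski dense. Then $X$ is rational over $K$ if and only if $\Gal(\Kbar/K)$
does not act transitively on $\{P_1,\ldots,P_4\}$.
\end{thm}

For any prescribed Galois action on the planes, such cubic fourfolds are
parametrized by a rational variety over $K$, and the density assumption holds outside
a thin set (Proposition \ref{Prop:Existence}). A special case over $\Q$ reads as follows.

\begin{cor}[see Subsection \ref{Subsection:Counterexamples}]
\label{MainCor}
There is a smooth cubic fourfold $X$ over $\Q$ with the following properties.
\begin{enumerate}
\item $X$ is unirational over $\Q$, but not rational over $\Q$.
\item $X$ is rational over $\Q(\sqrt{13})$, $\Q(\sqrt{17})$, and $\Q(\sqrt{221})$,
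and hence over $\mathbb{R}$ and over $\Q_p$ for every prime $p$.
\item For all but finitely many $p$, the reduction of $X$ modulo $p$ is rational
over $\mathbb{F}_p$.
\end{enumerate}
\end{cor}

\begin{rem}
The irrationality statements rely on the preprints \cite{Iritani} and \cite{KKPY}.
What we take from them is stated in Theorem \ref{Thm:Atoms}.
All the other results we quote are classical.
\end{rem}

The method does not detect stable irrationality, so it leaves the next question open.

\begin{prob}
Are the cubic fourfolds constructed here stably rational over $K$?
\end{prob}

The rationality of cubic fourfolds has a long history over $\C$.
Those containing two disjoint planes have been known to be rational since classical
times, and larger rational families were found by several authors
(\cite{BeauvilleDonagi}, \cite{Hassett}, \cite{AHTV}, \cite{RussoStagliano}).
In 2025, Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY} proved that a very general
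cubic fourfold is irrational, using Iritani's formula for the quantum cohomology of
a blow-up \cite{Iritani}. They also set up their theory over non-closed fields.
Gu\'er\'e \cite{Guere} then showed that the primitive cohomology of a rational complex
cubic fourfold is that of a K3 surface as a rational Hodge structure.
On the arithmetic side, Frei, Hassett, and V\'arilly-Alvarado \cite{FHVA} studied the
rationality of reductions of cubic fourfolds modulo primes.
The result closest to Theorem \ref{Main1} is due to Frei and Ji \cite{FreiJi}, who
found a three-dimensional intersection of two quadrics which is irrational over $\Q$ and
rational at every place. Their obstruction is a torsor under the intermediate Jacobian.
A cubic fourfold has no intermediate Jacobian, and its Picard group and Brauer group
give no obstruction either. As far as we know, it was not known whether the principle
holds for cubic fourfolds over any number field.

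Here is the idea of the proof. Suppose that the Klein four-group permutes the four
planes transitively. Each of its elements preserves a pair of planes, although the
whole group preserves none. If all decomposition groups are cyclic, $X$ is therefore
rational at every place. This use of cyclic decomposition groups is a standard device;
see \cite{JahnelLoughran} and \cite{IshitsukaIto} for other geometric instances.

The difficulty is irrationality over $K$. The argument given in \cite{KKPY} for
cubic fourfolds requires that there be no invariant primitive class, whereas the sum
of the four planes provides one. What the theory still gives is that, if $X$ is
rational, its primitive cohomology contains the second cohomology of a surface $S$ over
$K$. This embedding is not known to respect integral structures or intersection forms.
We recover the intersection form on the algebraic classes of $S$ from the fact that
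Galois elements have integral spinor norms at every prime, both on $X$ and on $S$.
For the Klein four-group, the outcome is that $15$ would be a sum of three rational squares.

Section \ref{Section:Atoms} recalls the theory of atoms and produces the surface $S$.
Section \ref{Section:Spinor} collects facts on quadratic forms.
Section \ref{Section:Planes} treats the geometry and the monodromy of cubic fourfolds
with four disjoint planes. We prove Theorem \ref{Main2} in
Section \ref{Section:Criterion}, and deduce Theorem \ref{Main1} in
Section \ref{Section:Counterexamples}.

\subsection*{Notation}

Throughout, $K$ is a number field with a fixed algebraic closure $\Kbar \subset \C$.
For a smooth projective $K$-scheme $Y$, we put $H^i(Y) := H^i(Y(\C),\Q)$.
The Galois action on $H^{2i}(Y) \otimes \Q_\ell$ always means the action on
$H^{2i}_{\text{\'et}}(Y_{\Kbar},\Q_\ell(i))$. We write $\langle a_1,\ldots,a_n \rangle$
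for a diagonal symmetric bilinear form, and $a \sim b$ if $a/b$ is a square.
The symbol $V_4$ denotes the normal subgroup of order $4$ of $\mathfrak{S}_4$,
and $C_4$ denotes a subgroup generated by a $4$-cycle.

\section{Atoms and rationality of cubic fourfolds}
\label{Section:Atoms}

Let $\mathcal{G}$ be Andr\'e's motivic Galois group over $K$, formed with the Betti
realization (\cite[\S 4]{Andre}). Let $G \subset \mathcal{G}$ be the kernel of its action
on $\Q(1)$. It is a pro-reductive group over $\Q$ with the following properties.
\begin{enumerate}
\item[(G1)] For every smooth projective $K$-scheme $Y$, the group $G$ acts on the
graded ring $H^*(Y)$. It fixes the classes of algebraic cycles defined over $K$,
and preserves the intersection pairing.
\item[(G2)] There is a cocharacter of $G_\C$ acting on $H^{p,q}(Y)$ by $z^{p-q}$.
\item[(G3)] After tensoring with $\Q_\ell$, subrepresentations of cohomology groups
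of even degree are Galois-stable, and $G$-equivariant maps between them are
Galois-equivariant. The same holds with coefficients in $\Qbar$ and $\Qbar_\ell$.
\end{enumerate}
For (G3), note that the Galois group acts through $\mathcal{G}(\Q_\ell)$, and that
$\mathcal{G}$ is generated by $G$ and the weight cocharacter, which acts trivially
on $H^{2i}(Y)(i)$.

\begin{thm}[{\cite[\S\S 4--6]{KKPY}, \cite{Iritani}}]
\label{Thm:Atoms}
To each smooth projective $K$-scheme $Y$ one can attach a finite multiset $\At(Y)$ of
isomorphism classes of non-zero representations of $G$ over $\Qbar$, whose direct sum
is $H^*(Y) \otimes \Qbar$, in such a way that the following hold.
\begin{enumerate}
\item[(a)] If $Z \subset Y$ is smooth and connected of codimension $r \geq 2$, then
\[ \At(\Bl_Z Y) = \At(Y) + (r-1) \At(Z). \]
\item[(b)] If $Y$ is connected and its canonical class is nef, then $\At(Y)$ has the
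single member $H^*(Y) \otimes \Qbar$.
\item[(c)] If $X$ is a smooth cubic fourfold, every member of $\At(X)$ embeds in
$\big( \Q^2 \oplus H^4_{\prim}(X) \big) \otimes \Qbar$, where $G$ acts trivially on $\Q^2$.
\end{enumerate}
\end{thm}

\begin{rem}
These are the representations underlying the {\em atoms} of \cite[\S 5]{KKPY}, taken for
the motivic Galois group over $K$. They are the generalized eigenspaces of quantum
multiplication by the Euler vector field at a general $G$-fixed point of the base of big
quantum cohomology. Property (a) is the blow-up formula, and (b) says that the operator
has only one eigenvalue when the canonical class is nef. Property (c) is the calculation
used in \cite[\S 6]{KKPY} for very general cubic fourfolds. At a point of small quantum
cohomology, the operator is quantum multiplication by $3h$, where $h$ is the hyperplane
class. It kills $H^4_{\prim}(X)$ and has characteristic polynomial $t^2(t^3 - 3^6 q)$ on
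the span of the powers of $h$. The decomposition at a general fixed point refines the
decomposition at this point.
\end{rem}

The next proof follows the argument of \cite{KKPY} for very general cubic fourfolds.
Compare \cite{Guere} for a related statement on complex Hodge structures.

\begin{prop}
\label{Prop:Surface}
Let $X$ be a smooth cubic fourfold which is rational over $K$. Then there is a smooth
projective geometrically connected surface $S$ over $K$, with nef canonical class,
$p_g(S) = 1$, and $H^1(S) = 0$, and there is a $G$-equivariant injection
\[ H^2(S) \hookrightarrow H^4_{\prim}(X). \]
\end{prop}

\begin{proof}
By (G2), every representation of $G$ is graded by $p-q$ over $\C$.
The part of $H^*(X)$ with $p-q = 2$ is the line $H^{3,1}(X)$.
Let $E \in \At(X)$ be the member containing it.

The weak factorization theorem holds over $K$
(\cite[Theorem 0.3.1 and the remarks following it]{AKMW}). Thus $X$ and $\PP^4_K$ are
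joined by a chain of blow-ups and blow-downs of smooth projective $K$-varieties, along
smooth connected centers of dimension at most $2$. Since $G$ acts trivially on
$H^*(\PP^4_K)$, Theorem \ref{Thm:Atoms} (a) shows that $E \in \At(Z)$ for one of the
centers $Z$. Then $H^{2,0}(Z) \neq 0$, so $Z$ is a surface whose geometric components
have positive geometric genus. It is obtained by blowing up closed points from a
connected surface $S$ over $K$ with nef canonical class. Closed points only contribute
classes with $p = q$, so $E \in \At(S)$. By (b), we get $E \cong H^*(S) \otimes \Qbar$.

Comparing gradings, we see that $S$ has no odd cohomology and that
$\dim H^{2,0}(S) = 1$. The geometric components of $S$ are conjugate, so there is only
one. Hence $H^*(S) = \Q^2 \oplus H^2(S)$. By (c) and semisimplicity, $H^2(S)$ embeds in
$H^4_{\prim}(X)$ over $\Qbar$. Injectivity is an open condition on the $\Q$-vector space
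of equivariant maps, so there is an embedding over $\Q$.
\end{proof}

\section{Spinor norms and Witt classes}
\label{Section:Spinor}

Let $V$ be a non-degenerate symmetric bilinear space over a field $F$ of characteristic
zero. The {\em spinor norm} is the homomorphism
\[ \theta_V \colon \Or(V) \longrightarrow F^{\times}/F^{\times 2} \]
which sends the reflection in a non-isotropic vector $x$ to $(x \cdot x)/2$.
It is compatible with extensions of $F$ and is multiplicative in orthogonal sums.
If the form is multiplied by $c \in F^{\times}$, then $\theta_V(g)$ is unchanged when
$\det g = 1$, and is multiplied by $c$ when $\det g = -1$.
Also, $\theta_V(-1) \sim 2^{\dim V} \det V$.

\begin{lem}
\label{Lem:Spinor}
Let $\Lambda$ be a non-zero unimodular lattice over $\Z_\ell$, which is even if $\ell = 2$.
Then the spinor norm of every isometry of $\Lambda$ has even valuation.
\end{lem}

\begin{proof}
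The form $(x \cdot x)/2$ is a non-singular quadratic form over $\Z_\ell$.
On $\SO(\Lambda)$, the spinor norm is the connecting map of the flat $\mu_2$-covering
$\mathrm{Spin}(\Lambda) \to \SO(\Lambda)$ (\cite[Ch.\ IV]{Knus}). It therefore takes values
in $H^1_{\mathrm{fppf}}(\Z_\ell,\mu_2) = \Z_\ell^{\times}/\Z_\ell^{\times 2}$.
There is $x \in \Lambda$ for which $(x \cdot x)/2$ is a unit. The reflection in $x$
preserves $\Lambda$, has determinant $-1$, and has a unit as its spinor norm.
\end{proof}

We write $[V]$ for the class of $V$ in the Witt group of $\Q$.
We use three standard facts (\cite[Chs.\ IV, V]{SerreCourse}).
\begin{enumerate}
\item[(W1)] An indefinite unimodular lattice over $\Z$ of signature $(r,s)$ has
Witt class $(r-s)[\langle 1 \rangle]$.
\item[(W2)] The forms $\langle 3,3,3,3 \rangle$ and $\langle 1,1,1,1 \rangle$ are
isometric over $\Q$.
\item[(W3)] The form $\langle 15,-1,-1,-1 \rangle$ is anisotropic over $\Q$, because
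$15 \equiv 7 \pmod 8$.
\end{enumerate}

\section{Cubic fourfolds containing four disjoint planes}
\label{Section:Planes}

\subsection{The classes of the planes}
\label{Subsection:Classes}

Let $X$ be a smooth cubic fourfold over $K$ containing a Galois-stable set of four
pairwise disjoint planes $P_1,\ldots,P_4$. Let $L$ be as in Theorem \ref{Main2}, and put
$\Gamma := \Gal(L/K) \subset \mathfrak{S}_4$.

We refer to \cite[Ch.\ 6]{Huybrechts} for the following facts.
The lattice $H^4(X(\C),\Z)$ is unimodular of signature $(21,2)$. Its primitive part is
even of determinant $3$. We have
\[ h^2 \cdot h^2 = 3, \qquad h^2 \cdot P_i = 1, \qquad P_i \cdot P_i = 3, \]
and two distinct planes in $X$ have intersection number $0$ or $\pm 1$.

Let $A \subset H^4(X)$ be the span of $h^2,P_1,\ldots,P_4$, and let $T := A^{\perp}$. Put
\[ w := 3(P_1 + P_2 + P_3 + P_4) - 4h^2, \]
and let $W$ be the span of the differences $P_i - P_j$. Then $w \cdot w = 60$.
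The three vectors $P_1 + P_i - P_j - P_k$, where $\{i,j,k\} = \{2,3,4\}$, have square $12$
and form an orthogonal basis of $W$. Thus we have orthogonal decompositions
\begin{equation}
\label{Eq:A}
A = \Q h^2 \oplus \Q w \oplus W \cong \langle 3,15,3,3,3 \rangle,
\qquad H^4_{\prim}(X) = \Q w \oplus W \oplus T.
\end{equation}
The space $T$ has dimension $18$, signature $(16,2)$, and determinant $\sim 15$.
All the summands are $G$-stable, because the span of the planes is the image of the
Gysin map of the $K$-subscheme $P_1 \cup \cdots \cup P_4$.

A transposition of two planes acts on $A$ as the reflection in $P_i - P_j$, which has
square $6$. If $s(\gamma) \in \{0,1\}$ is the parity of $\gamma \in \mathfrak{S}_4$,
it follows that
\begin{equation}
\label{Eq:ThetaA}
\theta_A(\gamma) \sim 3^{s(\gamma)}.
\end{equation}

\begin{defn}
We call $X$, with its four planes, {\em Galois-generic} if the image of
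$\Gal(\Kbar/L)$ is Zariski dense in $\Or(T \otimes \Q_2)$.
\end{defn}

This is the assumption of Theorem \ref{Main2}. Note that it involves the full
orthogonal group, and not only its identity component.

\subsection{Two rationality constructions}

Both constructions below are well known (see \cite{Hassett}).

\begin{lem}
\label{Lem:Rational}
Let $X$ be a smooth cubic fourfold over a perfect field $F$.
\begin{enumerate}
\item If $X$ contains a Galois-stable pair of disjoint planes, it is rational over $F$.
\item Suppose that $F$ has characteristic zero, and that $X$ contains a Galois-stable
set of four pairwise disjoint planes on which the Galois group is not transitive.
Then $X$ is rational over $F$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Over $\overline{F}$, choose coordinates $x = (x_1,x_2,x_3)$ and $y = (y_1,y_2,y_3)$ in
which the planes are $P = \{y=0\}$ and $P' = \{x=0\}$. The equation of $X$ is
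$f + f' = 0$, where $f$ and $f'$ have bidegrees $(2,1)$ and $(1,2)$. Neither is zero,
since otherwise $X$ would be singular along one of the planes. Send a pair of points of
$P$ and $P'$ to the third point of $X$ on the line joining them:
\[ P \times P' \dashrightarrow X, \qquad ([x],[y]) \longmapsto [\,f'(x,y)\,x : -f(x,y)\,y\,]. \]
This map is birational, with inverse $[x:y] \mapsto ([x],[y])$. It is symmetric in $P$ and
$P'$. Hence $X$ is birational over $F$ either to $\PP^2 \times \PP^2$ or to the Weil
restriction of $\PP^2$ from a quadratic extension. Both are rational over $F$.

(2) If there is an orbit of size $2$, we apply (1). Otherwise one plane $P$ is defined
over $F$. Projection from $P$ makes $\Bl_P X$ a fibration over $\PP^2_F$ whose generic
fiber is a smooth quadric surface. Each of the other three planes maps isomorphically to
$\PP^2$, so the generic fiber has a zero-cycle of degree $3$. By Springer's theorem, it
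has a rational point. It is then rational over $F(\PP^2)$.
\end{proof}

\subsection{The parameter space}

Four pairwise disjoint planes in $\PP^5_\C$ can be written as
\[ P_1 = \{x = 0\}, \quad P_2 = \{y = 0\}, \quad P_3 = \{y = x\}, \quad P_4 = \{y = Bx\}, \]
where $B$ is a $3 \times 3$ matrix having neither $0$ nor $1$ as an eigenvalue.
We say they are in {\em general position} if $B$ has three distinct eigenvalues.
We may then assume that $B = \mathrm{diag}(b_1,b_2,b_3)$.
The lines meeting all four planes correspond to the eigenlines of $B$, so the condition
says that there are exactly three such lines. In particular, it does not depend on the
order of the planes. The three lines are
\[ \ell_i = \{\, x_j = y_j = 0 \ \text{ for } j \neq i \,\} \qquad (i = 1,2,3). \]

\begin{lem}
\label{Lem:Smooth}
The cubic forms vanishing on four planes in general position form a vector space
$\mathcal{V}$ of dimension $16$. A general member of $\mathcal{V}$ defines a smooth
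cubic fourfold.
\end{lem}

\begin{proof}
Grade the polynomial ring by the degrees in the three pairs $(x_i,y_i)$. The ideals of the
planes are homogeneous for this grading. A multihomogeneous form vanishes on the four
planes exactly when it vanishes at the points $(\infty,\infty,\infty)$, $(0,0,0)$,
$(1,1,1)$, $(b_1,b_2,b_3)$ of $(\PP^1)^3$. Any two of these points differ in every
coordinate. So, in each of the ten multidegrees of total degree $3$, there is a product
of three linear forms vanishing at any three of the points and not at the fourth.
Hence $\dim \mathcal{V} = 56 - 10 \cdot 4 = 16$.

Let $\Sigma_m$ be the union of the lines meeting the three planes other than $P_m$. It is a
Segre threefold, cut out by quadrics. For example, $\Sigma_4 = \{x \wedge y = 0\}$ and
$\Sigma_3 = \{Bx \wedge y = 0\}$. The product of a linear form vanishing on $P_m$ and a
quadric vanishing on $\Sigma_m$ belongs to $\mathcal{V}$. So a base point of $\mathcal{V}$
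outside the planes lies on $\Sigma_3 \cap \Sigma_4$, and hence on one of the lines $\ell_i$.

For a base point $z$, let $r(z)$ be the codimension in $\mathcal{V}$ of the forms singular
at $z$. If $z \in P_m$ lies on none of the lines $\ell_i$, then $z \notin \Sigma_m$, and
the products just described show that $r(z) \geq 3$. Now let $z \in \ell_i$. For
$j \neq i$, the forms
\[ (y_i - b_i x_i)(y_i x_j - x_i y_j), \qquad (y_i - x_i)(b_j y_i x_j - b_i x_i y_j) \]
belong to $\mathcal{V}$. Since $b_i \neq 1$, the differential at $z$ of one of them is a
non-zero combination of $dx_j$ and $dy_j$. There are two choices of $j$, so $r(z) \geq 2$.
In both cases $r(z)$ exceeds the dimension of the locus in which $z$ moves.
A general member of $\mathcal{V}$ is thus smooth at all base points. It is smooth
elsewhere by Bertini's theorem.
\end{proof}

Let $E$ be an \'etale $K$-algebra of degree $4$. Let $R$ be the Weil restriction from $E$
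to $K$ of the Grassmannian of planes in $\PP^5$. It is a rational variety of dimension
$36$ over $K$. Its geometric points are the quadruples of planes indexed by the four
$K$-homomorphisms $E \to \Kbar$. Let $U_E$ be the variety of quadruples in general
position together with a smooth cubic containing them. By Lemma \ref{Lem:Smooth}, it is a
dense open subset of a projectivized vector bundle of rank $16$ over an open subset of $R$.
Hence $U_E$ is smooth and rational over $K$, of dimension $51$. A point $u \in U_E(K)$ gives
a cubic fourfold $X_u$ over $K$ with four disjoint planes, which the Galois group permutes
as it permutes the homomorphisms $E \to \Kbar$.

\subsection{Monodromy}

Fix a base point of $U := U_E(\C)$. Let $\Lambda$ be the integral middle cohomology of the
corresponding cubic, and define $A$ and $T$ as in Subsection \ref{Subsection:Classes}.
Let $M \subset \Or(\Lambda)$ be the monodromy group of the family over $U$. It acts
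trivially on $A$, so we may regard it as a subgroup of $\Or(T)$.

\begin{lem}
\label{Lem:Monodromy}
The group $M$ is Zariski dense in $\Or(T)$.
\end{lem}

\begin{proof}
Let $\widetilde{U}$ be the universal cover of $U$. A point $\tilde{u}$ above $u$ determines
a marking $m_{\tilde{u}} \colon H^4(X_u,\Z) \to \Lambda$. The period map
$\wp(\tilde{u}) := m_{\tilde{u}}(H^{3,1}(X_u))$ takes values in one of the two components
$D$ of the $16$-dimensional manifold
\[ \{\, [\omega] \in \PP(T \otimes \C) \mid \omega \cdot \omega = 0,\
   \omega \cdot \overline{\omega} < 0 \,\}. \]
Let $M'$ be the group of isometries of $\Lambda$ which act trivially on $A$ and preserve $D$.
It contains $M$, and it has finite index in $\Or(T \cap \Lambda)$.

We first show that $M'$ is Zariski dense in $\Or(T)$. Its closure contains $\SO(T)$ by
Borel's density theorem \cite{BorelDensity}. The lattice $T \cap \Lambda$ is even and
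indefinite of rank $18$, and its discriminant group is generated by at most $5$ elements.
It therefore contains a hyperbolic plane (\cite[Corollary 1.13.5]{Nikulin}), and so a
vector $\delta$ with $\delta \cdot \delta = 2$. The reflection in $\delta$ preserves
$\Lambda$, and acts trivially on $A$ and on a negative definite plane of $T$. It is an
element of $M'$ of determinant $-1$.

It remains to prove $M = M'$. Suppose that $g\,\wp(\tilde{u}) = \wp(\tilde{u}')$ with
$g \in M'$. Then $m_{\tilde{u}'}^{-1} \, g \, m_{\tilde{u}}$ is a Hodge isometry preserving
$h^2$ and the classes of the four planes. By the global Torelli theorem
(\cite{Voisin}, \cite[Ch.\ 6, \S 3]{Huybrechts}), it is induced by an element
$f \in \PGL_6(\C)$ carrying $X_u$ to $X_{u'}$. A plane is determined by its class, in view
of the intersection numbers above. Hence $f u = u'$. A path from the identity to $f$ in
$\PGL_6(\C)$ gives a path from $u$ to $u'$ in $U$, along which parallel transport is
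$f_*$. It follows that $g \in M$.

This has two consequences. First, each fiber of $\wp$ lies above a single
$\PGL_6(\C)$-orbit, and so has dimension at most $35 = \dim U - \dim D$. Hence $\wp$ is an
open map. Second, the open sets $g\,\wp(\widetilde{U})$, for $gM \in M'/M$, are pairwise
disjoint.

Let $M'' \subset M'$ be a torsion-free subgroup of finite index. The period map from a
finite \'etale cover of $U$ to $M'' \backslash D$ is algebraic \cite{BorelExtension}.
Being open, it has image containing a dense Zariski open set. Thus the union of the sets
$g\,\wp(\widetilde{U})$ contains the complement of a proper closed analytic subset of $D$.
This union is therefore connected, and $M'/M$ has one element.
\end{proof}

\begin{prop}
\label{Prop:Existence}
For every \'etale $K$-algebra $E$ of degree $4$, the cubic fourfold $X_u$ is Galois-generic
for all $u \in U_E(K)$ outside a thin set. In particular, such points $u$ are Zariski
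dense in $U_E$.
\end{prop}

\begin{proof}
Let $\Pi$ be the image of the \'etale fundamental group of $U_E$ acting on the middle
cohomology of a fiber, with coefficients in $\Z_2(2)$. It is a compact $2$-adic Lie group
containing $M$. By Serre's form of Hilbert's irreducibility theorem for such groups
(\cite[\S 10.6]{SerreMW}), the Galois representation attached to $X_u$ has image $\Pi$ for
all $u$ outside a thin set. For such $u$, the image of $\Gal(\Kbar/L)$ is the subgroup of
$\Pi$ fixing the classes of the four planes. It contains $M$, and we apply
Lemma \ref{Lem:Monodromy}. The last assertion holds because $U_E$ is rational over $K$.
\end{proof}

\section{The rationality criterion}
\label{Section:Criterion}

This section proves Theorem \ref{Main2}. If $\Gamma$ is not transitive, $X$ is rational
over $K$ by Lemma \ref{Lem:Rational}. So we assume that $X$ is Galois-generic, that
$\Gamma$ is transitive, and that $X$ is rational over $K$, and we derive a contradiction.

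Every transitive subgroup of $\mathfrak{S}_4$ contains $V_4$ or is generated by a $4$-cycle.
Replacing $K$ by an intermediate field of $L/K$ preserves rationality and
Galois-genericity. We may thus assume that
\[ \Gamma = V_4 \qquad \text{or} \qquad \Gamma = C_4. \]
In the first case, $W$ is the sum of the three non-trivial characters of $V_4$. In the
second case, $W$ is the sum of a line on which a generator acts by $-1$ and a plane on
which it acts as a rotation of order $4$.

\subsection{The cohomology of the surface}

Let $S$ be the surface given by Proposition \ref{Prop:Surface}. By Galois-genericity and
(G3), the representation $T$ of $G$ is absolutely irreducible. By transitivity, $W$ has no
invariant vector. So no two of $\Q w$, $W$, $T$ have a common irreducible constituent.
The image of $H^2(S)$ in $\Q w \oplus W \oplus T$ contains $T$ because $p_g(S) = 1$. It
contains $w$ because $S$ has an ample class $\eta$ defined over $K$. We obtain a
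decomposition of representations of $G$
\[ H^2(S) = N \oplus T_S, \qquad N = \Q \eta \oplus N', \]
where $T_S \cong T$, and $N'$ is isomorphic to a subrepresentation of $W$. The three
summands are orthogonal, since they are self-dual and have no common constituent.

By (G3), the Galois action on $N \otimes \Q_\ell$ comes from an action of $\Gamma$ on $N$
which does not depend on $\ell$. This action is by isometries of the intersection form of
$S$. The space $N$ is of type $(1,1)$ by (G2), so $N'$ is negative definite by the Hodge
index theorem.

Since $T$ is absolutely irreducible, its invariant bilinear form is unique up to a scalar.
Thus the form on $T_S$ is $-\lambda$ times the form on $T$, for some
$\lambda \in \Q^{\times}$. We have $\lambda > 0$, because the positive index of $H^2(S)$ is
$2p_g(S) + 1 = 3$, while that of $T$ is $16$. As $\dim T$ is even and $H^2(S)$ contains a
unimodular lattice, we get
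\begin{equation}
\label{Eq:Det}
|\det N| \sim 15.
\end{equation}

\subsection{Comparison of spinor norms}

The following lemma transfers information on intersection numbers from $X$ to $S$.
It plays the part that the Artin--Tate formula \cite{Tate} plays over finite fields,
where the eigenvalues of Frobenius determine the discriminant of the N\'eron--Severi group
up to squares.

\begin{lem}
\label{Lem:Comparison}
Let $\ell$ be a prime. If $\ell = 2$, assume that $S$ is a K3 surface. Then $\lambda$ has
even $\ell$-adic valuation, and so has $3^{s(\gamma)} \theta_N(\gamma)$ for every
$\gamma \in \Gamma$.
\end{lem}

\begin{proof}
For $g \in \Gal(\Kbar/K)$, write $\det(g \mid T \otimes \Q_\ell) = (-1)^{\epsilon(g)}$ with
$\epsilon(g) \in \{0,1\}$. The determinant of the Galois action on $H^4(X) \otimes \Q_\ell$
is independent of $\ell$, by \cite{Deligne} and Chebotarev's density theorem. The same is
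clear for $A \otimes \Q_\ell$. Hence $\epsilon$ is independent of $\ell$.

Let $\gamma \in \Gamma$ be the image of $g$, and let
$t \in \Q_\ell^{\times}/\Q_\ell^{\times 2}$ be the spinor norm of $g$ on $T \otimes \Q_\ell$.
By (\ref{Eq:ThetaA}), the spinor norms of $g$ on $H^4(X) \otimes \Q_\ell$ and on
$H^2(S) \otimes \Q_\ell$ are
\[ 3^{s(\gamma)} \, t \qquad \text{and} \qquad
   \theta_N(\gamma) \, (-\lambda)^{\epsilon(g)} \, t, \]
respectively. Both have even valuation by Lemma \ref{Lem:Spinor}. For odd $\ell$, we apply
that lemma to the middle cohomology of $X$ and of $S$ with coefficients in $\Z_\ell$, modulo
torsion. For $\ell = 2$, we apply it to the K3 lattice and to the primitive lattice of $X$.
These are even and unimodular over $\Z_2$, and passing to the primitive part does not
change the spinor norm because $g$ fixes $h^2$. Multiplying, we find that
\[ \lambda^{\epsilon(g)} \, 3^{s(\gamma)} \, \theta_N(\gamma) \]
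has even valuation.

By Galois-genericity, some element of $\Gal(\Kbar/L)$ has $\epsilon = 1$. So every pair in
$\Gamma \times \{0,1\}$ occurs as $(\gamma,\epsilon(g))$. The pairs $(\mathrm{id},1)$ and
$(\gamma,0)$ give the two assertions.
\end{proof}

\begin{lem}
\label{Lem:K3}
We have $N' \cong W$, and $S$ is a K3 surface.
\end{lem}

\begin{proof}
Put $n := \dim N'$. Then $b_2(S) = 19 + n$ and $\chi(\mathcal{O}_S) = 2$. Noether's formula
gives
\[ K_S^2 = 24 - (21 + n) = 3 - n. \]
The canonical class $K_S$ is $G$-invariant, so it lies in $\Q \eta$.

Suppose that $n \leq 2$. Then $K_S$ spans $\Q \eta$, and $\det N \sim (3-n) \det N'$.
By the description of $W$ above, on each proper $\Gamma$-stable subspace of $W$ some
element of $\Gamma$ acts as $-1$. Choose such an element $\gamma$ for $N'$. Then
$\theta_N(\gamma) \sim 2^n \det N'$. By Lemma \ref{Lem:Comparison} with $\ell = 5$, the
$5$-adic valuation of $\det N'$ is even. The same is then true of $\det N$, contrary to
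(\ref{Eq:Det}).

Therefore $n = 3$ and $K_S^2 = 0$. Since $\eta^2 > 0$, the canonical class is numerically
trivial. By the classification of surfaces, a surface with numerically trivial canonical
class, $p_g = 1$, and $b_1 = 0$ is a K3 surface.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{Main2}]
By Lemma \ref{Lem:K3}, we may use Lemma \ref{Lem:Comparison} at every prime. The number
$\lambda$ is positive. The sign of $\theta_N(\gamma)$ is $(-1)^{s(\gamma)}$, because $N'$ is
negative definite and $\gamma$ has determinant $(-1)^{s(\gamma)}$ on it. Hence
\begin{equation}
\label{Eq:Global}
\lambda \sim 1, \qquad \theta_N(\gamma) \sim (-3)^{s(\gamma)} \quad (\gamma \in \Gamma).
\end{equation}

We compute $N$ in two ways. By the first relation, $[T_S] = -[T]$. The K3 lattice has
signature $(3,19)$. So (W1) gives
\[ [N] - [T] = -16\,[\langle 1 \rangle], \qquad [A] + [T] = 19\,[\langle 1 \rangle]. \]
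By (\ref{Eq:A}) and (W2), we have $[A] = 4[\langle 1 \rangle] + [\langle 15 \rangle]$.
Adding the two equations, we get $[N] = [\langle -1,-15 \rangle]$. Since $\dim N = 4$,
this means
\begin{equation}
\label{Eq:N}
N \cong \langle 1,-1,-1,-15 \rangle.
\end{equation}
Next we use the second relation in (\ref{Eq:Global}).

\smallskip
\noindent
{\em The case $\Gamma = V_4$.}
The line $\Q\eta$ and the three eigenlines in $N'$ are orthogonal. They give
$N \cong \langle d,-a_1,-a_2,-a_3 \rangle$ with $d, a_i > 0$. For $i \neq j$, some element
of $V_4$ acts by $-1$ on the $i$-th and $j$-th eigenlines and fixes the other two lines.
It is an even permutation with spinor norm $a_i a_j$. By (\ref{Eq:Global}), we have
$a_1 \sim a_2 \sim a_3$. From $\det N \sim -15$ we get $d \sim 15 a_1$. Thus $N$ is a scalar
multiple of $\langle 15,-1,-1,-1 \rangle$, and is anisotropic by (W3). But the form
(\ref{Eq:N}) is isotropic.

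\smallskip
\noindent
{\em The case $\Gamma = C_4$.}
Let $\gamma$ be a generator, and let $e$ be a non-zero vector of the plane in $N'$ on which
$\gamma^2 = -1$. Then $e$ and $\gamma e$ are orthogonal and have the same square. So
$N \cong \langle d,-a,-b,-b \rangle$ with $d,a,b > 0$, where $\gamma$ acts by $-1$ on the
second line. On the plane, $\gamma$ is a product of the reflections in $e$ and in
$e + \gamma e$, and has spinor norm $(-b/2)(-b) \sim 2$. Hence
$\theta_N(\gamma) \sim -a$. By (\ref{Eq:Global}), we have $a \sim 3$, and then $d \sim 5$.

Since $-1$ is a square in $\Q_5$, the form $\langle -b,-b \rangle$ is hyperbolic over $\Q_5$.
By (\ref{Eq:N}) and Witt cancellation, $\langle 5,-3 \rangle \cong \langle -1,-15 \rangle$
over $\Q_5$. Every unit represented by the second form is a square modulo $5$. The first
form represents $-3$, which is not a square modulo $5$.

\smallskip
Both cases are impossible, so $X$ is not rational over $K$.
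\end{proof}

\section{Counterexamples to the local-global principle}
\label{Section:Counterexamples}

\subsection{Construction over an arbitrary number field}
\label{Subsection:Counterexamples}

\begin{lem}
\label{Lem:Biquadratic}
Let $p \neq q$ be primes congruent to $1$ modulo $4$, such that $q$ is a square modulo $p$.
Then every completion of $\Q$ contains one of $\sqrt{p}$, $\sqrt{q}$, $\sqrt{pq}$.
\end{lem}

\begin{proof}
By quadratic reciprocity, $\sqrt{q} \in \Q_p$ and $\sqrt{p} \in \Q_q$. Every other place is
unramified in $\Q(\sqrt{p},\sqrt{q})$. Its decomposition group is cyclic, and so fixes one
of the three quadratic subfields.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1}]
Choose primes $p \equiv 1 \pmod 4$ and $q \equiv 1 \pmod{4p}$ which are unramified in $K$.
The field $K \cap \Q(\sqrt{p},\sqrt{q})$ is unramified at all primes, so it equals $\Q$.
Hence $L := K(\sqrt{p},\sqrt{q})$ has degree $4$ over $K$.

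By Proposition \ref{Prop:Existence} with $E = L$, there is a Galois-generic cubic fourfold
$X$ over $K$ with four disjoint planes which $\Gal(L/K)$ permutes simply transitively.
It is not rational over $K$ by Theorem \ref{Main2}. Over each of the three quadratic
extensions of $K$ contained in $L$, the planes form two Galois-stable pairs. So $X$ is
rational over these three fields by Lemma \ref{Lem:Rational} (1). Every completion $K_v$
contains one of them by Lemma \ref{Lem:Biquadratic}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{MainCor}]
We run the same argument with $K = \Q$, $p = 13$, and $q = 17$, which satisfy the hypothesis
of Lemma \ref{Lem:Biquadratic}. This gives (2), and irrationality over $\Q$.

The cubic $X$ has a pair of distinct conjugate points over $\Q(\sqrt{13})$. The line through
them either lies in $X$ or meets $X$ in a third point, so $X(\Q) \neq \emptyset$. Hence $X$
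is unirational over $\Q$ by \cite{Kollar}.

At all but finitely many primes, the reduction of $X$ is smooth and the four planes remain
disjoint. Frobenius permutes them by an element of $V_4$, and thus preserves a pair.
Now (3) follows from Lemma \ref{Lem:Rational} (1).
\end{proof}

\subsection{Concluding remarks}

\begin{rem}
The counterexamples are not isolated. For $L$ as above, all points of $U_L(K)$ outside a
thin set give counterexamples. They are therefore Zariski dense in a $16$-dimensional
subvariety of the $20$-dimensional moduli space of cubic fourfolds, and they fall into
infinitely many isomorphism classes over $\Kbar$.
\end{rem}

\begin{rem}
A cubic containing four conjugate planes is found by solving $40$ linear equations in
$56$ unknowns. The examples above come from Hilbert's irreducibility theorem, and we have
not certified a particular equation. To do so, it would suffice to check the two
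consequences of Galois-genericity used in Section \ref{Section:Criterion}: the group
$\Gal(\Kbar/L)$ acts absolutely irreducibly on $T \otimes \Q_2$, and one of its elements
has determinant $-1$ there.
\end{rem}

\end{document}
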